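\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\renewcommand{\t}{\mathfrak t}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\uS}{\underline S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\pH}{{}^{p}\mathcal H}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Polyhedrality and a decomposition theorem for momentum maps]{Polyhedrality of the stratification of the momentum polytope and a decomposition theorem for symplectic reduced spaces}
\author{Claude}
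\date{Autonomous unpublished manuscript}

\begin{abstract}
Mol showed that a proper momentum map of a compact connected Lie group is equivariantly locally trivial over the strata of a natural integral affine stratification. We prove that, on a connected manifold, these strata are the open faces of a convex polyhedral subdivision determined by the regular values, and that no coarser stratification has this property. We also give a normal form for the momentum map across strata. With it we extend linear variation to the closures of the strata and prove a decomposition theorem for the maps that collapse one reduced space onto another. As an application we obtain Kirwan surjectivity for the intersection cohomology of arbitrary singular reduced spaces of compact Hamiltonian manifolds. No K\"ahler structure is assumed.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A proper algebraic map is locally trivial over the strata of a stratification of its image, and the decomposition theorem governs how its fibers degenerate between strata. For momentum maps, the analogue of the first fact is due to Mol \cite{Mol}. In this paper we determine the shape of his strata and study the degenerations between them.

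Let $G$ be a compact connected Lie group and $J:(S,\omega)\to\g^*$ a Hamiltonian $G$-space whose momentum map is proper as a map onto its image $\Delta$. Fix a maximal torus $T$ and a closed Weyl chamber $\t^*_+$. Put $\Delta_+=\Delta\cap\t^*_+$ and define $J_+:S\to\Delta_+$ by $J(p)\in G\cdot J_+(p)$. For $x\in\Delta_+$ write
\[
S_x=J^{-1}(x),\qquad \uS_x=S_x/G_x,\qquad D_x=\bigcap_{p\in S_x}(\g_p^0)^{G_x}\subset\t^*,
\]
where $\g_p^0\subset\g_x^*$ is the annihilator of the isotropy algebra. By \cite[Theorem 1]{Mol}, $\Delta_+$ is locally closed and has a unique stratification into connected affine submanifolds with tangent spaces $D_x$. Each stratum lies in an open face of $\t^*_+$ and is open in an affine subspace with rational direction. Over each stratum $J$ is equivariantly locally trivial, and the classes $\varpi_x\in H^2(\uS_x;\R)$ of the reduced forms vary linearly \cite[Theorems 1 and 2]{Mol}.

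We call $J$ \textbf{convex} if $\Delta_+$ is convex and the fibers of $J$ are connected. This holds whenever $S$ is connected and $J$ is proper \cite{LMTW}. For convex $J$, let $F_0$ be the open face of $\t^*_+$ containing the relative interior of $\Delta_+$ and let $\mathbb A$ be the affine hull of $\Delta_+$. Then $J^{-1}(F_0)$ is a manifold. The \textbf{chambers} are the components of the set of regular values in $\Delta_+\cap F_0$ of $J:J^{-1}(F_0)\to\mathbb A$. If $\mathbb A=\t^*$, they are the components of the set of regular values of $J$ in $\Delta_+$ that lie in the interior of $\t^*_+$.

\begin{Thm}[Polyhedrality]\label{A}
Suppose that $J$ is convex.
\begin{itemize}
\item[(a)] Each stratum $\sigma$ is convex, and its closure $\overline\sigma$ in $\Delta_+$ is locally a translate of a rational polyhedral cone. The open faces of $\overline\sigma$ are strata. Two such closures are disjoint or meet in a common face.
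\item[(b)] The strata are exactly the open faces of the closures of the chambers.
\item[(c)] $J$ is equivariantly trivial over the whole of each stratum. Conversely, a connected subset of $\Delta_+$ over which $J$ is equivariantly locally trivial is contained in a stratum.
\end{itemize}
\end{Thm}

In particular, if $S$ is compact and connected, the stratification is a subdivision of the momentum polytope into convex polytopes. This description is announced in \cite{Mol} for tori and left open there for non-abelian groups. For tori, convexity of the chambers is classical \cite{GLS}. Proofs were recently given by Liu \cite{Liu} for proper momentum maps and by Wang and Yang \cite{WY} in the K\"ahler case. The main new difficulty in the non-abelian case is the strata on the walls of $\t^*_+$. The algebraic counterpart of Theorem \ref{A} is the fan of GIT classes \cite{DH,Th,Re,BH}. Convexity of $\Delta_+$ alone would not suffice: the disjoint union of two toric $4$-manifolds with strictly nested polygons has an annular stratum.

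The next result needs no convexity. It describes $J$ over a full neighbourhood of a point, and not only over the stratum through it.

\begin{Thm}[Normal form]\label{B}
Let $y\in\Delta_+$, $K=G_y$ and $D=D_y$. Let $D^\perp$ be the orthogonal complement of $D$ in $\kk^*$. All balls below are centered at the origin and sufficiently small.
\begin{itemize}
\item[(a)] For open balls $B\subset D$ and $B'\subset D^\perp$, the set $W=J^{-1}(y+B')$ is a submanifold. There are an invariant $D^*$-valued $1$-form $\theta$ on $W$ and a $K$-equivariant diffeomorphism $W\times B\to J^{-1}(y+B'+B)$ under which
\[
J(w,\beta)=J(w)+\beta,\qquad \omega=\omega|_W-d\langle\beta,\theta\rangle .
\]
\item[(b)] For a closed ball $\overline B\subset\kk^*$ there is a continuous $K$-equivariant map $s:J^{-1}(y+\partial\overline B)\to S_y$ whose mapping cylinder is $K$-equivariantly homeomorphic to $J^{-1}(y+\overline B)$. The homeomorphism is the identity on both ends, and under it $J[q,t]=y+t(J(q)-y)$.
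\end{itemize}
\end{Thm}

For $x\in\Delta_+$ near $y$, part (b) with radius $|x-y|$ gives a \textbf{collapse map} $s:\uS_x\to\uS_y$. The induced map $s^*$ is restriction from a small neighbourhood of $\uS_y$ in $S/G$, so it is the specialization map of \cite{Mol}. For convex $J$, Theorem \ref{A} identifies the cohomology of all reduced spaces over a stratum $\sigma$. Hence $s^*$ is defined for all $x\in\sigma$ and $y\in\overline\sigma$, without any choice of path.

\begin{Thm}[Linear variation up to the boundary]\label{C}
Suppose that $J$ is convex and let $\sigma$ be a stratum. There is a linear map $c:T\sigma\to H^2(\uS_x;\R)$, independent of $x\in\sigma$, such that
\[
s^*\varpi_y=\varpi_x+c(y-x)\qquad\text{for all }x\in\sigma,\ y\in\overline\sigma .
\]
If $\beta\in T\sigma$ is rational and $n$ is sufficiently divisible, then $nc(\beta)$ is, up to sign, the Chern class of the line bundle $S_x\times_{G_x}\C_{n\beta}$ over $\uS_x$.
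\end{Thm}

At regular values this is the theorem of Duistermaat and Heckman \cite{DuHe}. The behaviour of the class at a wall is studied in \cite{GS89} for quasi-free torus actions and in \cite{WY} for K\"ahler torus actions.

For convex $J$, each $\uS_x$ is stratified by orbit types, with even-dimensional strata and a connected open dense stratum \cite{SL}. Let $2d_x$ be its dimension. Let $\cI_x$ be its middle perversity intersection complex with $\Q$-coefficients, normalized to start in degree $0$. Thus $\cI_x[d_x]$ is perverse and $\mathbb H^\bullet(\cI_x)=IH^\bullet(\uS_x)$.

\begin{Thm}[Decomposition]\label{D}
Suppose that $J$ is convex. Let $y\in\overline\sigma$, and let $x\in\sigma$ be close to $y$ with $x-y$ rational and non-zero. Put $\Psi=Rs_*\cI_x[d_x]$ and $\eta=c(x-y)$.
\begin{itemize}
\item[(a)] For all $k\ge0$, the map $\eta^k:\pH^{-k}(\Psi)\to\pH^k(\Psi)$ is an isomorphism.
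\item[(b)] There are local systems $\mathcal E_{\Sigma,k}$ on the strata $\Sigma$ of $\uS_y$ such that
\[
\Psi\cong\bigoplus_{\Sigma,k}IC(\overline\Sigma,\mathcal E_{\Sigma,k})[-k].
\]
\item[(c)] The map $s$ is surjective with connected fibers, and $\cI_y$ is a direct summand of $Rs_*\cI_x$.
\end{itemize}
\end{Thm}

Points $x$ as in the theorem exist whenever $\sigma\neq\{y\}$. The following corollary extends the injectivity in \cite[Proposition 1]{Mol} from regular to arbitrary values $y$.

\begin{Cor}\label{cor}
For convex $J$, $x\in\sigma$ and $y\in\overline\sigma$, there is an injection $IH^\bullet(\uS_y)\to IH^\bullet(\uS_x)$ compatible with $s^*$. If $\sigma$ is a chamber, then $s^*:H^\bullet(\uS_y;\Q)\to H^\bullet(\uS_x;\Q)$ has the same kernel as the natural map $H^\bullet(\uS_y;\Q)\to IH^\bullet(\uS_y)$.
\end{Cor}

Finally, we give an application. By the shifting trick, it is no restriction to state it at the value $0$.

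\begin{Thm}[Kirwan surjectivity]\label{E}
Let $S$ be compact and connected with $0\in\Delta$. Let $\cA$ be the derived push-forward of $\Q$ along $EG\times_GS_0\to\uS_0$. There is a morphism $\kappa:\cA\to\cI_0$ that is the identity on $\cH^0=\Q$, and every such morphism has a section. Consequently, the composition
\[
H_G^\bullet(S;\Q)\to H^\bullet_G(S_0;\Q)\xrightarrow{\ \kappa\ }IH^\bullet(\uS_0)
\]
is surjective.
\end{Thm}

Such a surjection was known for projective varieties \cite{Kir86,Wo} and for Hamiltonian circle actions \cite{LT}. Kiem and Woolf \cite{KW} proved a decomposition theorem for blow-ups of reduced spaces and used it to construct Kirwan maps in general. Surjectivity remained open; see the introduction of \cite{DRS}. We do not claim that $\kappa$ is canonical, or that the local systems in Theorem \ref{D} are semisimple. Nor do we treat the disconnected groups and groupoids of \cite[\S3]{Mol}.

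\medskip
\textbf{\underline{Outline:}} In \S1 we attach a fan to each local model and prove Theorem \ref{A}(a),(b). In \S2 we prove Theorems \ref{B}, \ref{A}(c) and \ref{C}. In \S3 we prove Theorems \ref{D} and \ref{E} and Corollary \ref{cor}.

\medskip
\textbf{\underline{Conventions:}} Our sign convention is $\iota_{\xi_S}\omega=d\langle J,\xi\rangle$. We fix an invariant inner product on $\g$. Rationality refers to the weight lattice $\Lambda^*$ of $T$, and a weight $\nu$ corresponds to the character $\exp\xi\mapsto e^{2\pi i\langle\nu,\xi\rangle}$. Cones in a fan may contain lines, and $\gamma^\circ$ is the relative interior of a cone $\gamma$. From \cite{Mol} we use only the existence of the stratification with the properties recalled above.

\section{Polyhedrality}
\subsection{Local models}
\subsubsection{Cross-sections}
Fix $y\in\Delta_+$ and put $K=G_y$, a connected group containing $T$. The set $\mathfrak S=K\cdot\{x\in\t^*_+\mid G_x\subset K\}$ is open in $\kk^*$. By the cross-section theorem \cite{LMTW}, $\cR=J^{-1}(\mathfrak S)$ is a Hamiltonian $K$-manifold with momentum map $\mu=J-y$, and $G\times_K\cR\to S$ is an open embedding. The manifold $\cR$ depends only on the open face of $\t^*_+$ containing $y$. For small $\varepsilon$, the sets $\{|\mu|\le\varepsilon\}$ are compact and form a neighbourhood basis of $S_y$ in $\cR$.

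``Dominant'' will mean dominant for $K$. A small $\lambda\in\t^*$ is dominant if and only if $y+\lambda\in\t^*_+$, and then $G_{y+\lambda}=K_\lambda$.

\begin{lemma}\label{cells}
There are an open ball $B\subset\t^*$ around $0$ and a finite arrangement of rational linear hyperplanes with the following property. For each relatively open cell $e$ of the arrangement, $y+(e\cap B)$ lies in one stratum or misses $\Delta_+$.
\end{lemma}
\begin{proof}
Choose $B$ so that $\Delta_+\cap(y+B)$ is closed in $y+B$ and meets only finitely many strata, all with $y$ in their closure. Choose the arrangement so that their tangent spaces are among its flats. If $y+(e\cap B)$ meets a stratum $\sigma$, then $e\subset T\sigma$, so the intersection is open in $y+(e\cap B)$. These open subsets partition a closed subset of the connected set $y+(e\cap B)$, which gives the claim.
\end{proof}

In particular, for $x\in\Delta_+$ near $y$ the segment $(y,x]$ lies in one stratum.

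\subsubsection{The model at a point}\label{model}
Let $p\in S_y$ and $H=K_p$. Let $V$ be the symplectic slice at $p$, with an invariant compatible Hermitian structure and quadratic momentum map $J_V$. The Marle--Guillemin--Sternberg theorem \cite{GS84,SL} identifies an invariant neighbourhood of $p$ in $\cR$, which we call a \textbf{chart}, with a neighbourhood of $[1,0,0]$ in
\[
Y=\{(k,\xi,v)\in K\times\kk^*\times V\mid \xi|_\h=J_V(v)\}/H,\qquad \mu[k,\xi,v]=k\xi .
\]
The \textbf{scaling} $[k,\xi,v]\mapsto[k,t\xi,\sqrt t\,v]$ commutes with $K$ and multiplies $\mu$ by $t$. As $t\to0$ it moves any point into the chart.

Let $\lambda$ lie in the open face $F$ of the dominant cone, so that $K_\lambda=K_F$ and $(\kk_\lambda^*)^{K_\lambda}=\spn F$. Put
\[
P_F=K/K_F\times V,\qquad N_\lambda=\{(kK_F,v)\in P_F\mid (k\lambda)|_\h=J_V(v)\}.
\]
Sending $z=(kK_F,v)$ to $q=[k^{-1},k\lambda,v]$ identifies $N_\lambda/H$ with $\mu^{-1}(\lambda)/K_F$, and $K_q=k^{-1}H_zk$.

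\subsubsection{Its algebraic description}
As in \cite{Sj98}, we study the model by invariant theory. Let $P=K/T\times V$. For $\nu\in\Lambda^*$, let $L_\nu$ be the corresponding homogeneous line bundle on $K/T$, pulled back to $P$. It descends to $P_F$ if $\nu\in\spn F$, and then $H_z$ acts on its fiber at $z=(kK_F,v)$ through $h\mapsto\nu(k^{-1}hk)^{\pm1}$. We choose complex structures and signs so that, for $\nu\in F$, the bundle $L_\nu$ is ample on $P_F$ and $N_\nu$ is the zero set of the associated momentum map of $H$.

Let $A_\nu$ be the space of $H$-invariant algebraic sections of $L_\nu$ over $P$. It vanishes unless $\nu$ is dominant. The algebra $\bigoplus_\nu\Gamma(K/T,L_\nu)\otimes\C[V]$ is finitely generated, hence so is its invariant subalgebra $\bigoplus_\nu A_\nu$. Fix non-zero generators $f_i\in A_{\nu_i}$.

For rational $\lambda\in F$, put $Q_\lambda=\operatorname{Proj}\bigoplus_nA_{n\lambda}$, where $n\ge 0$ runs over the integers with $n\lambda\in\Lambda^*$. This is the good quotient by $H^\C$ of the $\lambda$-semistable locus $P^{ss}_F$. It is empty or a normal irreducible variety, projective over $Q_0=V/\!/H^\C$.

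We use the Kempf--Ness theorem in the following form. It follows from \cite{KN} and \cite[\S6]{Ki}, applied to the product of $V$ with the affine cone over $K/K_F$; see also \cite[\S2]{Sj95}.
\begin{itemize}
\item[(KN)] The set $N_\lambda$ lies in $P_F^{ss}$, and $N_\lambda/H\to Q_\lambda$ is a continuous bijection. For $z\in N_\lambda$, the orbit $H^\C z$ is closed in $P_F^{ss}$ and the stabilizer is $(H_z)^\C$.
\end{itemize}
By scaling $V$, the same holds for $N_{t\lambda}$ and the same $Q_\lambda$, for every real $t>0$.

\subsection{The fan of a local model}
For $z\in P$, let $C(z)$ be the cone spanned by the $\nu_i$ with $f_i(z)\ne0$. There are finitely many such cones. The largest is $C_p$, the cone spanned by all the $\nu_i$. For rational $\lambda$, the set
\[
P(\lambda)=\{z\in P\mid\lambda\in C(z)\}
\]
is the preimage of the $\lambda$-semistable locus. So $N_\lambda\neq\emptyset$ if and only if $\lambda\in C_p$. For $z\in P(\lambda)$, let $C_\lambda(z)$ be the smallest face of $C(z)$ containing $\lambda$. For rational $\lambda\in C_p$, put
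\[
\gamma(\lambda)=\bigcap_{z\in P(\lambda)}C_\lambda(z).
\]
Part (b) of the next lemma is an instance of the GIT fan of Berchtold and Hausen \cite{BH}. We include a proof.

\begin{lemma}\label{fan}
Let $\lambda\in C_p$ be rational.
\begin{itemize}
\item[(a)] We have $\lambda\in\gamma(\lambda)^\circ$ and $\spn\gamma(\lambda)=\bigcap_{q\in\mu^{-1}(\lambda)}(\kk_q^0)^{K_\lambda}$, where $q$ ranges over the fiber in $Y$.
\item[(b)] The cones $\gamma(\lambda)$ form a finite rational fan with support $C_p$.
\item[(c)] The map $\pi:Q_\lambda\to Q_0$ is surjective with connected fibers.
\end{itemize}
\end{lemma}
\begin{proof}
A rational $\nu$ lies in $C_\lambda(z)$ if and only if there are integers $a,b\geq1$ and sections $f\in A_{a\nu}$, $g\in A_{b\lambda-a\nu}$ with $(fg)(z)\neq0$. Since $fg\in A_{b\lambda}$, we obtain:
\begin{equation}\label{dep}
C_\lambda(z)\text{ depends only on the image of $z$ in }Q_\lambda .
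\end{equation}

(a) The cone $\gamma(\lambda)$ is a finite intersection of cones that have $\lambda$ in their relative interior. So $\lambda\in\gamma(\lambda)^\circ$, and its span is the intersection of their spans. By \eqref{dep} and (KN), it suffices to prove
\[
\spn C_\lambda(z)=(\kk_q^0)^{K_\lambda}
\]
when the image $\bar z\in P_F$ of $z$ lies in $N_\lambda$ and corresponds to $q$.

Since $C(z)$ is dominant, $C_\lambda(z)\subset\overline F$. So each generator $\nu_i$ of $C_\lambda(z)$ with $f_i(z)\neq0$ gives an invariant section on $P_F$ that is non-zero at $\bar z$. Then $H_{\bar z}$ acts trivially on the fiber of $L_{\nu_i}$, and $\nu_i$ annihilates $\kk_q$.

Conversely, $(\kk_q^0)^{K_\lambda}$ is spanned by the characters $\beta$ of $K_\lambda$ that are trivial on $K_q$. For such $\beta$, by (KN), $L_\beta$ has a nowhere vanishing invariant section over $H^\C\bar z$. Choose $n\geq1$ and $f\in A_{n\lambda}$ with $f(\bar z)\ne0$. The orbit is closed in the affine variety $\{f\ne0\}\subset P_F$. So the section extends to this variety, and by averaging it extends invariantly. Multiplying by a power $f^m$ gives an element of $A_{\beta+mn\lambda}$ that is non-zero at $z$. The same applies to $-\beta$. Hence $\lambda\pm\varepsilon\beta\in C(z)$ for small $\varepsilon$, so $\beta\in\spn C_\lambda(z)$.

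(b) Let $\lambda'\in\gamma(\lambda)$ be rational. Then $\lambda'\in\overline F$ and $P(\lambda)\subset P(\lambda')$. This inclusion induces a morphism $Q_\lambda\to Q_{\lambda'}$ over $Q_0$. It is proper, and it is dominant because $P$ is irreducible. So it is surjective, and \eqref{dep} gives
\[
\gamma(\lambda')=\bigcap_{z\in P(\lambda)}C_{\lambda'}(z).
\]
Here $C_{\lambda'}(z)$ is the smallest face of $C_\lambda(z)$ containing $\lambda'$. Therefore $\gamma(\lambda')$ is the smallest face of $\gamma(\lambda)$ containing $\lambda'$.

All these cones are rational. It follows that the family is closed under taking faces, and that two members whose relative interiors meet are equal. So it is a fan. Its support is closed and contains the rational points of $C_p$, so it equals $C_p$.

(c) Surjectivity is the case $\lambda'=0$ above. A regular function on $Q_\lambda$ is integral over $A_0$, because $\pi$ is proper. It therefore pulls back to an invariant rational function on the smooth variety $P$ that is regular everywhere. So it lies in $A_0$. Thus $\pi_*\mathcal O=\mathcal O$, and the fibers are connected by Zariski's theorem.
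\end{proof}

For rational non-zero $\lambda\in C_p$, let $M_\lambda=\bigsqcup_{t\geq0}N_{t\lambda}/H$ be the part of $Y/K$ lying over the ray through $\lambda$. Let $\pi_V:V\to Q_0$ be the quotient map and define
\[
\rho=(\pi_V(v),t):M_\lambda\to Q_0\times[0,\infty).
\]

\begin{lemma}\label{ray}
The map $\rho$ is proper and is a homeomorphism over $t=0$. Over $t>0$, the bijections of \textup{(KN)} form a homeomorphism onto $Q_\lambda\times(0,\infty)$ that identifies $\rho$ with $\pi\times\id$. The part of $M_\lambda$ with $t>0$ is dense.
\end{lemma}
\begin{proof}
Embed $Q_0$ in affine space by homogeneous invariants. The components of $(J_V,\pi_V)$ are then homogeneous, and by (KN) their only common zero is $0$. So this map is proper. Since $|J_V|\le t|\lambda|$ on $N_{t\lambda}$, the map $\rho$ is proper too. The two continuous bijections in the statement are therefore proper, hence homeomorphisms.

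The image under $\rho$ of the closure of $\{t>0\}$ is closed. By Lemma \ref{fan}(c) it contains $Q_0\times(0,\infty)$, so it contains $Q_0\times\{0\}$. As $\rho$ is injective over $t=0$, density follows.
\end{proof}

\subsection{From local to global}
\begin{prop}\label{locfan}
Suppose that $S_y$ is connected. There are a rational fan $\mathcal F$ and a ball $B$ such that the components of the intersections of the strata with $y+B$ are the sets $y+(\gamma^\circ\cap B)$, for $\gamma\in\mathcal F$.
\end{prop}
\begin{proof}
Let $p\in S_y$ and let $\lambda\neq0$ be rational. By Lemma \ref{ray}, if $\lambda\in C_p$, then every point of $S_y$ in the chart at $p$ is a limit of points with $\mu\in K\cdot\R_{>0}\lambda$. If $\lambda\notin C_p$, no such point is. So $C_p$ is locally constant in $p$, and hence equal to a fixed cone $C$.

Cover $S_y$ by charts at $p_1,\dots,p_r$. The associated fans all have support $C$, so their common refinement $\mathcal F$ is a fan with support $C$. Take $B$ as in Lemma \ref{cells}, small enough that the charts cover $\mu^{-1}(B)$. Refine the arrangement so that the dominant cone and all cones of $\mathcal F$ are unions of cells.

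Let $\lambda\in B$ be rational and dominant. Every point of $S_{y+\lambda}$ lies over $\lambda$ in one of the $r$ models. Conversely, a point over $\lambda$ in one of the models can be scaled to a point of $S_{y+t\lambda}$ with the same stabilizer, for small $t>0$. Moreover $\lambda$ and $t\lambda$ lie in the same cell. Hence $y+\lambda\in\Delta_+$ if and only if $\lambda\in C$. In that case Lemma \ref{fan}(a) gives
\[
D_{y+\lambda}=\bigcap_{i=1}^r\spn\gamma_i(\lambda)=\spn\gamma,
\]
where $\gamma=\bigcap_i\gamma_i(\lambda)$ is the cone of $\mathcal F$ with $\lambda\in\gamma^\circ$. Every cell contains rational points of $B$, so the same conclusions hold for all $\lambda\in B$.

We now have two partitions of $\Delta_+\cap(y+B)$ into connected affine submanifolds with the same tangent spaces. They have the same germs at every point, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(a),(b)]
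We argue as in the Tietze--Nakajima theorem. A stratum $\sigma$ is connected and open in its affine hull. If it is not convex, there are $a,b,c\in\sigma$ with $[a,b]\cup[b,c]\subset\sigma$ and $[a,c]\not\subset\sigma$. Replace $c$ by the first point of $[b,c]$ with this property, and let $y$ be the first point of $[a,c]$ outside $\sigma$. Then $y\in\Delta_+$ by convexity.

The triangle $abc$ with $[y,c]$ removed is a convex subset of $\sigma$. By Proposition \ref{locfan}, near $y$ it lies in $y+\gamma^\circ$ for a single $\gamma\in\mathcal F$. So $a-y\in\gamma^\circ$ and $c-y\in\gamma$. These vectors point in opposite directions, so $0\in\gamma^\circ$ and $y\in\sigma$. This contradiction shows that $\sigma$ is convex.

Let $y\in\overline\sigma$. Since $\sigma\cap(y+B)$ is connected, $\overline\sigma$ agrees near $y$ with $y+\gamma$ for a single $\gamma\in\mathcal F$. The cone of $\mathcal F$ with $0$ in its relative interior is the largest linear subspace of $\gamma$. So the stratum through $y$ and the open face of $\overline\sigma$ through $y$ agree near $y$. By connectedness, the open faces of $\overline\sigma$ are strata. A non-empty intersection $\overline\sigma\cap\overline{\sigma'}$ is convex, closed in $\Delta_+$ and a union of open faces of each set. It is therefore a face of each. This proves (a).

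Strata of dimension $\dim\mathbb A$ lie in $F_0$. Let $y\in\Delta_+\cap F_0$. Near $y$ we have $\Delta_+\subset F_0$, so $\cR=J^{-1}(F_0)$ near $S_y$. The differential of $J|_\cR$ at $p\in S_y$ has image $\g_p^0$. Hence $\g_p^0\subset T\mathbb A$, and $y$ is a regular value of $J^{-1}(F_0)\to\mathbb A$ if and only if $D_y=T\mathbb A$. So the chambers are the strata that are open in $\mathbb A$. Their union is dense in $\Delta_+$, and (b) follows from (a) and local finiteness.
\end{proof}

The last paragraph also shows the following. If $x$ lies in a chamber, then $S_x$ is a manifold and all its isotropy algebras equal the ideal $D_x^0\subset\g_x$. In particular $\uS_x$ is a symplectic orbifold, and $\cI_x=\Q$.

\section{The normal form and linear variation}
\subsection{Along a stratum}\label{along}
Let $y\in\sigma$, with $K$, $\cR$ and $\mu$ as before, and put $D=T\sigma$. On an invariant neighbourhood of $J^{-1}(\sigma)$ in $\cR$ there are invariant $1$-forms $\theta_\beta=\langle\beta,\theta\rangle$, linear in $\beta\in D$, with
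\begin{equation}\label{theta}
\theta_\beta(\xi_S)=\langle\beta,\xi\rangle\qquad(\xi\in\kk).
\end{equation}
Indeed, for $p\in J^{-1}(\sigma)$ the element $\beta$ is $K$-fixed and annihilates $\kk_p$. So it defines an invariant form on $K/K_p$. Pull this back to a tube around $Kp$ and patch with an invariant partition of unity. By Cartan's formula, $d\theta_\beta$ is basic.

\begin{proof}[Proof of Theorem \ref{B}(a)]
We adapt the normal form at regular values \cite{GS89}. Let $\mathfrak a\subset\kk$ be the annihilator of $D^\perp$, a central subalgebra dual to $D$. By \eqref{theta} it acts locally freely near $S_y$. So, near $S_y$, the set $\mu^{-1}(D^\perp)$ is a regular level of the momentum map of $\mathfrak a$. It is thus a coisotropic submanifold whose null directions are generated by $\mathfrak a$.

On $\mu^{-1}(D^\perp)\times D$ consider the closed invariant form $\omega-d\langle\beta,\theta\rangle$. By \eqref{theta} it is non-degenerate along $\beta=0$ and has momentum map $\mu+\beta$. The equivariant coisotropic embedding theorem \cite{GS84} gives a $K$-equivariant symplectomorphism between a neighbourhood of $S_y\times\{0\}$ and a neighbourhood of $S_y$ in $\cR$, equal to the identity on $\beta=0$. After shrinking, it intertwines the momentum maps. For small $B$ and $B'$, its domain contains $W\times B$ and its image contains $\mu^{-1}(B'+B)$. These two sets are the preimages of $B'+B$, so they correspond.
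\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(c)]
Define invariant vector fields $X_\beta$ by $\iota_{X_\beta}\omega=-\theta_\beta$. By \eqref{theta}, $dJ(X_\beta)=\beta$. For $x\in\sigma$, the segment $[y,x]$ lies in $\sigma$ and has compact preimage. So the time-one flow of $X_{x-y}$ is defined on $S_y$ and maps it onto $S_x$. These flows give a $K$-equivariant homeomorphism $S_y\times\sigma\to J^{-1}(\sigma)$ over $\sigma$. Both it and its inverse are restrictions of smooth maps. Applying $G\times_K(-)$ gives the trivialization.

For the converse, suppose that $J$ is equivariantly locally trivial over a connected set $Z\subset\Delta_+$, and let $y\in Z$. So over a neighbourhood of $y$ in $Z$, both $J_+$ and $G\cdot Z\to Z$ are $G$-equivariantly trivial. Let $x\in Z$ be near $y$. Then $G_x$ is conjugate to $K$ and contained in it, so $x-y$ is $K$-fixed.

Let $p\in S_y$ and $H=K_p$. The trivialization gives a point near $p$ in $J_+^{-1}(x)$ with stabilizer $H$. Moving it by a small element of $G$, we get a point $[k,x-y,v]$ in the chart at $p$ whose stabilizer is conjugate to $H$. This forces $v\in V^H$, so $(x-y)|_\h=J_V(v)=0$. Finitely many $p$ suffice to cut out $D_y$. Hence $x-y\in D_y$ for all $x\in Z$ near $y$. So $Z$ lies locally in a stratum, and by connectedness it lies in a single one.
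\end{proof}

\subsection{Across strata}
Give $\cR$ an invariant metric compatible with $\omega$. The following estimate is a variant of the gradient inequalities in \cite{Ne,Le}.

\begin{lemma}\label{estimate}
There is a constant $C$ such that, for all $q\in\cR$ near $S_y$ and all $\xi\in\kk$,
\[
\langle\mu(q),\xi\rangle^2\le C\,|\mu(q)|\,|\xi_S(q)|^2 .
\]
\end{lemma}
\begin{proof}
By conjugation we may assume $\xi\in\t$. It then suffices to prove the estimate for the momentum map $\mu_T$ of $T$, since $|\mu_T|\le|\mu|$. By compactness we may work in the local model of the $T$-action at a point $p\in S_y$. There
\[
\mu_T=\alpha+\zeta,\qquad \alpha\in\t_p^0,\qquad \zeta=\sum|z_i|^2w_i,
\]
with fixed $w_i\perp\t_p^0$. Moreover $|\xi_S|^2$ is comparable to $|\xi'|^2+\sum\langle w_i,\xi\rangle^2|z_i|^2$, where $\xi'$ is the component of $\xi$ orthogonal to $\t_p$. For $|\alpha|\le1$ we have $\langle\alpha,\xi\rangle^2\le|\alpha||\xi'|^2$.

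Among the tuples with $0\le t_i\le|z_i|^2$ and $\sum t_iw_i=\zeta$, choose one minimizing $\sum t_i$. The $w_i$ with $t_i>0$ satisfy no non-trivial relation with non-negative coefficients, since subtracting a small multiple of one would lower the sum. So their convex hull misses $0$. As there are finitely many subsets of the $w_i$, we get $\sum t_i\le C'|\zeta|$ for a constant $C'$. By Cauchy--Schwarz,
\[
\langle\zeta,\xi\rangle^2\le\Big(\sum t_i\Big)\sum t_i\langle w_i,\xi\rangle^2\le C'|\zeta|\sum|z_i|^2\langle w_i,\xi\rangle^2 .
\]
Since $|\alpha|,|\zeta|\le|\mu_T|$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(b)]
Patching the generators of the scalings in the charts gives an invariant vector field $X_0$ near $S_y$ with $d\mu(X_0)=\mu$. We modify it so that its backward flow converges.

Let $q$ be near $S_y$ with $\mu(q)\neq0$. We have $|d\langle\mu,\xi\rangle|=|\xi_S|$. So by Lemma \ref{estimate}, the functional $d\langle\mu,\xi\rangle_q\mapsto\langle\mu(q),\xi\rangle$ is well defined and has norm at most $(C|\mu(q)|)^{1/2}$. It is represented by a vector $w\in T_q\cR$ with
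\[
d\mu(w)=\mu(q),\qquad |w|^2\le C|\mu(q)| .
\]
By averaging we may take $w$ to be $K_q$-fixed.

The covector $\iota_{w-X_0(q)}\omega$ is $K_q$-fixed and vanishes on the tangent space to the orbit. By the slice theorem it equals $df_q$ for an invariant function $f$. The Hamiltonian vector field $X_f$ preserves $\mu$. So $X=X_0+X_f$ is invariant, equals $w$ at $q$, and near $Kq$ satisfies
\begin{equation}\label{X}
d\mu(X)=\mu,\qquad |X|^2\le2C|\mu| .
\end{equation}
Both conditions are convex. An invariant partition of unity thus gives an invariant field $X$ satisfying \eqref{X} on some set $\{0<|\mu|<\varepsilon_0\}$.

Its flow satisfies $\mu\circ\phi_u=e^u\mu$. By properness, it exists as long as $e^u|\mu|<\varepsilon_0$. The backward trajectory from $q$ has length at most $2(2C|\mu(q)|)^{1/2}$. So for $\varepsilon<\varepsilon_0$, the maps $\phi_u$ converge uniformly on $\{|\mu|=\varepsilon\}$, as $u\to-\infty$, to a continuous equivariant map $s$ into $S_y$. The assignment $[q,t]\mapsto\phi_{\log t}(q)$, together with the identity of $S_y$, is a continuous bijection from the compact mapping cylinder of $s$ onto $\{|\mu|\le\varepsilon\}$. It is therefore a homeomorphism, and it has the stated properties.
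\end{proof}

\subsection{Linear variation}
The class $\varpi_x$ is defined in Sjamaar's de Rham complex \cite{Sj05}. This consists of the basic forms on the principal part of $S_x$ that extend smoothly to a neighbourhood, and it is an acyclic resolution of $\R$ on $\uS_x$. Likewise, the basic forms on a manifold with a compact group action give an acyclic resolution of $\R$ on the orbit space \cite{Ko}. Restriction of basic forms is a map of resolutions, so it induces restriction in cohomology.

\begin{proof}[Proof of Theorem \ref{C}]
Put $c(\beta)=-[d\theta_\beta]$, with $\theta$ the form attached to $\sigma$ in \S\ref{along}. Two choices of $\theta$ differ by a basic form, so $c$ is well defined. The classes $c(\beta)$ for different $x\in\sigma$ are restrictions of a single class, so they correspond under the trivialization.

Let $y\in\overline\sigma$ and let $x\in\sigma$ be near $y$. Near $S_y$ in the cross-section at $y$, put $\alpha=\iota_{X_0}\omega$. This form is invariant, and $\alpha(\xi_S)=-\langle\mu,\xi\rangle$. So $\omega-d\alpha$ is closed and $K$-basic, and it defines a class $\widetilde\varpi$ on a neighbourhood of $\uS_y$ in $\cR/K$.

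On $S_y$ the form $\alpha$ is basic, so $\widetilde\varpi$ restricts to $\varpi_y$. On $S_x$ the form $\alpha+\theta_{x-y}$ is $G_x$-basic by \eqref{theta}, so $\widetilde\varpi$ restricts to
\[
[\omega+d\theta_{x-y}]=\varpi_x+c(y-x).
\]
Inside this neighbourhood, $s$ is homotopic to the inclusion of $\uS_x$. This proves the formula for $x$ near $y$. Taking $y\in\sigma$ shows that $x\mapsto\varpi_x$ is affine on $\sigma$ with linear part $c$, and the formula follows for all $x$.

Now let $\beta$ be rational. There are finitely many orbit types in $S_x$. So for sufficiently divisible $n$, the weight $n\beta$ is a character of $G_x$ that is trivial on all stabilizers. On tubes covering $S_x$, choose smooth maps $g_j$ to $S^1$ that are equivariant for this character. The invariant functions $g_j/g_l$ are transition functions of the line bundle or of its dual. The forms $\theta_{n\beta}-\frac1{2\pi i}d\log g_j$ are basic primitives of $d\theta_{n\beta}$, and their differences are $\frac{1}{2\pi i}d\log(g_l/g_j)$. The \v Cech--de Rham description of the Chern class gives the last claim.
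\end{proof}

\section{Push-forwards along the collapse maps}
\subsection{The decomposition theorem}\label{dec}
The map $s$ need not be algebraic in any chart. We show that $Rs_*\cI_x$ is nevertheless locally isomorphic to an algebraic push-forward, because it is a complex of nearby cycles.

\begin{lemma}\label{nearby}
Let $\rho:M\to Z\times[0,1)$ be a proper map of locally compact Hausdorff spaces. Suppose that it is a homeomorphism over $Z\times\{0\}$, and that over $Z\times(0,1)$ it has the form $f\times\id:X\times(0,1)\to Z\times(0,1)$. Let $i:Z\to M$ and $j:X\times(0,1)\to M$ be the inclusions. Then
\[
i^*Rj_*\pr_X^*\mathcal G\cong Rf_*\mathcal G,
\]
naturally in the bounded below complex $\mathcal G$ on $X$.
\end{lemma}
\begin{proof}
Let $i_0$ and $j_0$ be the corresponding inclusions into $Z\times[0,1)$. By proper base change for $\rho$ and for $f$, the left-hand side is
\[
i_0^*R\rho_*Rj_*\pr_X^*\mathcal G=i_0^*Rj_{0*}\pr_Z^*Rf_*\mathcal G .
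\]
This equals $Rf_*\mathcal G$ because intervals are contractible.
\end{proof}

We use two known results.
\begin{itemize}
\item[(BBD)] Let $\pi:X\to Z$ be a projective morphism of complex varieties and $\eta$ the Chern class of a $\pi$-ample line bundle. Then $\eta^k:\pH^{-k}(R\pi_*IC_X)\to\pH^k(R\pi_*IC_X)$ is an isomorphism for all $k\ge0$. Each $\pH^k(R\pi_*IC_X)$ is a direct sum of intersection complexes of irreducible subvarieties with coefficients in local systems \cite[\S6.2]{BBD}, \cite{dCM}.
\item[(Del)] Let $\Psi$ be a bounded object of a triangulated category with a t-structure. If $\eta:\Psi\to\Psi[2]$ induces isomorphisms $\eta^k:\pH^{-k}\Psi\to\pH^k\Psi$ for all $k\geq0$, then $\Psi\cong\bigoplus_k\pH^k(\Psi)[-k]$ \cite{De}.
\end{itemize}
On $\uS_y$ we use the middle perversity t-structure on complexes constructible for the orbit type stratification \cite[\S2.1]{BBD}. A chart identifies an open subset of $\uS_y$ with one of $Q_0$, and under this identification the strata are complex submanifolds \cite[Theorem 2.10]{Sj95}. So in charts this is the usual perverse t-structure.

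\begin{proof}[Proof of Theorem \ref{D}]
\emph{Step 1: the local form of $\Psi$.} Put $\lambda=x-y$. Let $M\subset\cR/K$ be the part lying over the segment $[y,x)$. Write $i:\uS_y\to M$ and $j:M^\circ=M\setminus\uS_y\to M$ for the inclusions. For sufficiently divisible $n$, the character $n\lambda$ of $G_x$ defines a line bundle $\mathcal L$ on $M^\circ$.

We have two descriptions of $M$ to which Lemma \ref{nearby} applies.
\begin{itemize}
\item By Theorem \ref{B}(b), $M$ is the open mapping cylinder of $s$, and $M^\circ=\uS_x\times(0,1)$. Here $\mathcal L$ is pulled back from $\uS_x$, and its Chern class is $\pm n\eta$ by Theorem \ref{C}.
\item In the chart at $p\in S_y$, the space $M$ is an open subset of $M_\lambda$. By Lemma \ref{ray}, $M^\circ$ is there an open subset of $Q_\lambda\times(0,1)$. Here $\mathcal L$ is the descent of $L_{n\lambda}^{\pm1}$, which is the pull-back of $\mathcal O(n)^{\pm1}$. The bundle $\mathcal O(n)$ on $Q_\lambda$ is $\pi$-ample.
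\end{itemize}
In both descriptions, the intersection complex of the first factor pulls back to the intersection complex $\cI_{M^\circ}$ of $M^\circ$, by topological invariance \cite{GM}. The complex $i^*Rj_*\cI_{M^\circ}$ and the action of $c_1(\mathcal L)$ on it are local on $M$. So Lemma \ref{nearby} gives
\begin{equation}\label{local}
\Psi\cong i^*Rj_*\cI_{M^\circ}[d_x]\ \text{ on }\uS_y,\qquad \Psi\cong R\pi_*IC_{Q_\lambda}\ \text{ near the orbit of }p .
\end{equation}
Under the second isomorphism, $\eta$ acts as a non-zero multiple of $c_1(\mathcal O(n))$.

Write $V=V^H\oplus V'$. Then $\pi$ is the product of $\id_{V^H}$ with the corresponding map for $V'$, and the stratum through the orbit of $p$ is locally $V^H\times\{0\}$. So $\Psi$ is constructible for the orbit type stratification.

\emph{Step 2: proof of (a) and (b).} Whether a morphism of perverse sheaves is an isomorphism can be checked locally. So (a) follows from \eqref{local} and (BBD). By (Del), $\Psi\cong\bigoplus_k\pH^k(\Psi)[-k]$ globally.

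By (BBD), each $\pH^k(\Psi)$ is locally a sum of intersection complexes. Its summands are constructible for the stratification. So, on small open sets $U$, it is a sum over the strata $\Sigma$ of intermediate extensions of local systems on $\Sigma\cap U$.

An intermediate extension has no non-zero subobject or quotient supported on the boundary. Hence there are no non-zero morphisms between summands belonging to different strata, over any open set. The projections onto the $\Sigma$-summands are therefore unique. They glue, because morphisms of perverse sheaves form a sheaf \cite[\S2.1]{BBD}. Being an intermediate extension is a local property, so (b) follows.

\emph{Step 3: proof of (c).} The reduced spaces are locally homeomorphic to normal varieties, so $\cH^0(\cI_x)=\Q$. Hence $\cH^{-d_x}(\Psi)=s_*\Q$, whose stalks are the groups $H^0$ of the fibers of $s$. By \eqref{local} this sheaf is locally $\pi_*\Q$, which has rank one by Lemma \ref{fan}(c). So the fibers of $s$ are non-empty and connected, and $s_*\Q=\Q$.

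Restricting (b) to the open stratum $\Sigma_0$ gives $\mathcal E_{\Sigma_0,\,d_y-d_x}=\cH^{-d_x}(\Psi)|_{\Sigma_0}=\Q$. The corresponding summand of $\Psi$ is $\cI_y[d_x]$.
\end{proof}

The inclusion $\cI_y\to Rs_*\cI_x$ and the projection onto this summand are isomorphisms on $\cH^0=\Q$. We normalize both to be the identity there.

\begin{proof}[Proof of Corollary \ref{cor}]
If $y\in\sigma$, use the trivialization over $\sigma$. Otherwise, use it to move $x$ to a point as in Theorem \ref{D}. The two compositions
\[
\Q\to\cI_y\to Rs_*\cI_x,\qquad \Q\to Rs_*\Q\to Rs_*\cI_x
\]
agree, since they agree on $\cH^0$. Taking hypercohomology gives the first claim. The second follows because $\cI_x=\Q$ when $x$ lies in a chamber.
\end{proof}

\subsection{Kirwan surjectivity}
The second step below approximates $BG$ by a space of matrices. This device is familiar in algebraic geometry; compare \cite{Wo,Kin}.

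\begin{proof}[Proof of Theorem \ref{E}]
\emph{Step 1: existence of $\kappa$.} Choose a chamber with $0$ in its closure and a point $x$ in it as in Theorem \ref{D}. If the chamber contains $0$, take $x=0$ and $s=\id$ instead. Let $T'$ be a central torus of $G_x$ whose Lie algebra is complementary to $D_x^0$. It acts on $S_x$ with finite stabilizers, and $S_x/T'=\uS_x$. So the derived push-forward of $\Q$ along $EG\times_{T'}S_x\to\uS_x$ is $\Q=\cI_x$.

The equivariant map $s:S_x\to S_0$ induces a map $EG\times_{T'}S_x\to EG\times_GS_0$, hence a morphism $\cA\to Rs_*\cI_x$. Composing with the projection onto $\cI_0$ gives $\kappa$.

\emph{Step 2: a morphism $\cI_0\to\cA$.} Embed $G$ in $SU(n)$ and choose $m$ with $m-n\geq d_0$. Let $E=\operatorname{Hom}(\C^n,\C^m)$. The subset $E^\circ$ of injective maps is $2(m-n)$-connected. Let $G'=G\times S^1$ act on $S'=S\times E$, with the circle acting by scalars. With suitable normalization, the momentum map is
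\[
J'(p,e)=(J(p)+J_E(e),|e|^2).
\]
It is proper, hence convex, and its reduced space at $0$ is $\uS_0$. The point $\lambda=(0,\varepsilon)$ lies in its image, because $J_E$ vanishes on multiples of isometric embeddings. We take $\varepsilon>0$ small and rational.

Apply Theorem \ref{D} to $S'$ with $y=0$ and $x=\lambda$, and let $M$, $i$ and $j$ be as in \S\ref{dec}. We obtain a morphism $\cI_0\to i^*Rj_*\cI_{M^\circ}$. Let $k:M^{\rm inj}\to M$ be the inclusion of the open subset of $M^\circ$ where $e\in E^\circ$. The stabilizers over $M^{\rm inj}$ are finite, so $\cI_{M^\circ}$ restricts to $\Q$ there. Restriction gives a morphism
\[
\cI_0\to\mathcal B:=i^*Rk_*\Q .
\]

Let $\mathcal K$ be the derived push-forward of $\Q$ along $EG'\times_{G'}J'^{-1}([0,\lambda))\to M$. Finiteness of stabilizers gives $k^*\mathcal K=\Q$, and so a morphism $u:i^*\mathcal K\to\mathcal B$. Restricting to $S_0$ and to $G$ gives a morphism $i^*\mathcal K\to\cA$.

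We claim that $u$ is an isomorphism on cohomology sheaves in degrees at most $2(m-n)$. Let $p\in S_0$, with model data $(H,V)$. The model of $S'$ at $(p,0)$ has data $(H',V\oplus E)$, where $H'=H\times S^1$. Since $\lambda$ is central, $P_F=V\oplus E$. Also $Q_0=V/\!/H^\C$. The stalk of $\mathcal K$ at this orbit is $H^\bullet(BH';\Q)$.

The $n\times n$ minors of $e$ are $H$-invariant, so they lie in $A_\nu$ for a positive multiple $\nu$ of $\lambda$. Their non-vanishing loci cover $V\times E^\circ$. So this set is the preimage of an open subset of $Q_\lambda$. The group $H'^{\C}$ acts on it properly with finite stabilizers, because it maps with finite kernel onto a closed subgroup of $GL_n(\C)$. That open subset of $Q_\lambda$ is therefore the orbit space $(V\times E^\circ)/H'^\C$.

Let $U$ run through a neighbourhood basis of the origin of $Q_0$ for which $U_V=\pi_V^{-1}(U)\subset V$ is star-shaped. By Lemma \ref{ray}, the sets $\rho^{-1}(U\times[0,\delta))$ form a neighbourhood basis of our orbit in $M$. Their intersections with $M^{\rm inj}$ are
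\[
(U_V\times E^\circ)/H'^\C\times(0,\delta).
\]
The rational cohomology of this space is $H^\bullet_{H'}(U_V\times E^\circ;\Q)$. Under this identification, $u$ is the natural map from $H^\bullet(BH';\Q)$. It is an isomorphism in degrees at most $2(m-n)$, since $U_V$ is contractible and $E^\circ$ is $2(m-n)$-connected. This proves the claim.

The cohomology sheaves of $\cI_0$ vanish in degrees above $2d_0$. So $\cI_0\to\mathcal B$ factors through the truncation $\tau_{\le2d_0}\mathcal B\cong\tau_{\le2d_0}i^*\mathcal K$. Composing with $i^*\mathcal K\to\cA$ gives a morphism $\iota:\cI_0\to\cA$. Each map in the construction preserves the section $1$ of $\cH^0$, so $\iota$ is the identity on $\cH^0$.

\emph{Step 3: conclusion.} Let $\kappa$ be any morphism as in the statement. Then $\kappa\circ\iota$ is an endomorphism of $\cI_0$ that is the identity over the open stratum. Since $\cI_0$ is a shifted intermediate extension, $\kappa\circ\iota=\id$. So $\kappa$ is surjective on hypercohomology. Finally, the restriction $H_G^\bullet(S;\Q)\to H_G^\bullet(S_0;\Q)$ is surjective, whether or not $0$ is a regular value, by Kirwan's theorem \cite{Kir84} together with the retraction of \cite{Le}.
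\end{proof}

\end{document}
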